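\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bn}{\mathbf n}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ub}{\underline b}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{conj}[Theorem]{Conjecture}
\theoremstyle{definition}
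\newtheorem{defi}[Theorem]{Definition}
\newtheorem{Convention}[Theorem]{Convention}
\numberwithin{equation}{section}

\title[Random square-tiled surfaces with many poles]{Random square-tiled surfaces with many poles\\ and the cascade of critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the decomposition into horizontal cylinders of a random square-tiled surface in the principal stratum of quadratic differentials, when the genus is fixed and the number $n$ of poles tends to infinity. Equivalently, we describe a random multicurve on a hyperbolic surface with $n$ cusps. The number of cylinders is linear in $n$, with Gaussian fluctuations. The largest cylinders have relative area of order $n^{-1/4}$, the largest singular layers have size of order $n^{7/8}$, and the whole nested structure has a scaling limit. This limit is built from the $7/6$-stable cascade, which gives the lengths of the loops of critical percolation on Liouville quantum gravity. The proof rests on an exact formula: the generating function of pointed square-tiled discs is a Coulomb wave function.
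\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $g\ge0$ and $n\ge4$. Let $\cQ_{g,n}$ be the moduli space of quadratic differentials with at most simple poles at $n$ labeled points of a curve of genus $g$, and let $\cQ(1^{4g-4+n},-1^n)$ be its principal stratum. The integer points of this stratum are square-tiled surfaces, and their asymptotic count gives the Masur--Veech volume $\Vol\cQ_{g,n}$. A square-tiled surface is a union of maximal horizontal cylinders. They are glued along the \emph{singular layers}, the connected components of the union of horizontal saddle connections.

Choose a surface of the stratum uniformly among those with at most $N$ squares, and let $N\to\infty$. The gluing pattern, the heights and the relative areas of the cylinders have a limiting law, which we call the law of a \emph{random square-tiled surface}. It is also the law of a random multicurve, in the sense of Mirzakhani, on a hyperbolic surface of genus $g$ with $n$ cusps.

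In this paper we determine the behavior of this law when $g$ is fixed and $n\to\infty$. We prove a central limit theorem for the number of cylinders, and we find the scaling limit of the decomposition. The large cylinders have height one and relative area of order $n^{-1/4}$. The large singular layers carry of the order of $n^{7/8}$ singularities. Two given poles are about $\frac{\sqrt3}{2\pi}\log n$ cylinders apart. The circumferences of nested cylinders converge to a multiplicative cascade driven by a stable process of index $7/6$. This cascade is known from a different subject: it is the one attached to critical percolation on random surfaces.

\subsection{Context}

Delecroix, Goujard, Zograf and Zorich~\cite{DGZZ1} wrote $\Vol\cQ_{g,n}$ as a sum over stable graphs, using the work of Kontsevich~\cite{Kon}, and identified the terms with the frequencies of multicurves of Mirzakhani~\cite{Mir}. With the asymptotics of Aggarwal~\cite{Agg}, they described random square-tiled surfaces of large genus~\cite{DGZZ2}: there are about $\frac12\log g$ cylinders, and all singularities lie on one layer. Delecroix and Liu~\cite{DL} proved that the areas then follow a Poisson--Dirichlet law. Duryev, Goujard and Yakovlev~\cite{DGY} extended the sum over stable graphs to odd strata, with such applications in mind. In their closing remark they single out the regime of many poles, where only the volume asymptotics was known, even for principal strata. We answer this question for principal strata in every genus.

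The volumes in this regime were computed by Athreya, Eskin and Zorich~\cite{AEZ} in genus zero. Their asymptotics in fixed genus was conjectured in~\cite{ABC} and proved by Chen, M\"oller and Sauvaget~\cite{CMS}; see also~\cite{YZZ}, and~\cite{RZ} for strata with many poles. The frequencies of one-component multicurves with many cusps are studied in~\cite{DGZZ3,Ren}. We use the results of~\cite{AEZ} and~\cite{CMS} as input.

The stable cascades were introduced by Chen, Curien and Maillard~\cite{CCM}, as limits of the loop lengths in the $O(n)$ model on Boltzmann quadrangulations of the disc. The corresponding volumes were treated by A\"id\'ekon, Da Silva and Hu~\cite{ADH}, and the nesting depth by Borot, Bouttier and Duplantier~\cite{BBD}. The index $7/6$ is that of critical percolation~\cite{BCM}. In the continuum it gives the lengths of the loops of $\mathrm{CLE}_6$ on $\sqrt{8/3}$-Liouville quantum gravity~\cite{MSW,ACSW}. This identification is not used in our proofs. Our theorems concern lengths, sizes and nesting; we make no claim about convergence of the flat metrics or of the curves themselves.

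Several ideas are borrowed. The decomposition along outermost cylinders is the gasket decomposition of~\cite{BBG}, and the passage from one generation to the cascade follows~\cite{CCM}. The exact formula uses the fact that the resolvent of an integrable kernel is integrable~\cite{IIKS}, in the spirit of the inverse spectral theory of Gelfand, Levitan and Krein. The martingale behind the central limit theorem is of a kind familiar for general branching processes~\cite{IKM}.

\subsection{Illustrative example: spheres and discs with few poles}

We use the weights of section~\ref{subsec:law}. In $\cQ(1,-1^5)$ there are $10$ gluing patterns with one cylinder, each of weight $\pi^4/120$, and $15$ patterns with two cylinders, each of weight $\pi^4/144$. A random surface thus has one cylinder with probability $4/9$ and two with probability $5/9$.

For large $n$ such lists are of no use, and we count discs instead. Give the weight $x$ to each pole. The discs with horizontal boundary of length $b$ have the generating function
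\[
W(b)=\frac{x^2}{2!}+\frac{b^2+\pi^2}{4}\cdot\frac{x^3}{3!}+\Big(\frac{b^4}{32}+\frac{\pi^2b^2}{8}+\frac{3\pi^4}{16}\Big)\frac{x^4}{4!}+\cdots
\]
Up to normalization, its coefficients are Masur--Veech polynomials of~\cite{ABC}. Put $\Psi=\partial_xW$ and $x=u-\pi^2u^2/8$. Then
\[
\Psi=u+\frac{b^2}{8}u^2+\Big(\frac{b^4}{192}-\frac{\pi^2b^2}{96}\Big)u^3+\cdots,
\]
and these terms satisfy the Coulomb wave equation
\[
4u\,\partial_u^2\Psi=b^2\Big(1-\frac{\pi^2u}{4}\Big)\Psi .
\]
We prove that it holds to all orders. Its turning point $u=4/\pi^2$ corresponds to the radius of convergence $x_c=2/\pi^2$. Near this point $\Psi$ behaves as an Airy function of $b^{2/3}\sqrt{x_c-x}$. Surfaces with $n$ poles correspond to $x_c-x\approx1/n$, so their widest cylinders have $b\approx n^{3/4}$, while their total area is about $2n$.

\subsection{Outline of the paper}

Section~\ref{sec:results} contains the definitions and the main results, Theorems~\ref{thm:A} and~\ref{thm:B}. In section~\ref{sec:counting} we compute the generating functions of discs and annuli. Section~\ref{sec:critical} gives their asymptotics at the critical point, and the scaling limit of one singular layer. Section~\ref{sec:discs} treats random discs. In section~\ref{sec:global} we glue the discs together and fix the number of poles. Section~\ref{sec:appl} contains applications and a conjecture. An estimate for an oscillatory integral is postponed to Appendix~\ref{app:airy}.

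\section{Limit theorems}\label{sec:results}

\subsection{Kontsevich polynomials and random square-tiled surfaces}\label{subsec:law}

For $2g-2+k>0$ put
\[
N_{g,k}(b_1,\dots,b_k)=\sum_{d_1+\dots+d_k=3g-3+k}\br{\tau_{d_1}\cdots\tau_{d_k}}_g\prod_i\frac{(b_i^2/4)^{d_i}}{d_i!},
\]
where the brackets are the intersection numbers of $\psi$-classes. This is $2^{-g}$ times the polynomial of~\cite{DGZZ1}. We set $N_{g,k}=0$ in the unstable cases.

The gluing pattern of a square-tiled surface is a stable graph $\Gamma$ of genus $g$ with $n$ labeled legs. Its vertices are the singular layers, its edges are the cylinders, and its legs are the poles. A vertex $v$ has a genus $g_v$ and a valency $n_v$, legs included. The corresponding layer carries
\[
s_v=2(2g_v-2+n_v)
\]
singularities. An edge $e$ has a width (circumference) $b_e$ and a height $h_e\ge1$. Legs have width $0$, and $\ub_v$ is the list of the $n_v$ widths at $v$. Consider the probability measure
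\begin{equation}\label{eq:law}
\PP_n=\frac1{Z_{g,n}}\cdot\frac1{|\Aut\Gamma|}\prod_vN_{g_v,n_v}(\ub_v)\prod_e\frac12\,b_e\,e^{-b_eh_e}\,db_e
\end{equation}
on triples $(\Gamma,\underline h,\ub)$, and put $\alpha_e=b_eh_e/(\ub\cdot\underline h)$.

The law of $(\Gamma,\underline h,\underline\alpha)$ under $\PP_n$ is that of the graph, heights and relative areas of a random square-tiled surface. Indeed, the count in~\cite[Theorem~1.5 and its proof]{DGZZ1} gives the density~\eqref{eq:law} with the cutoff $\ub\cdot\underline h\le1$ in place of the exponential; see also~\cite{DL}. Without this factor the measure is homogeneous of degree $d=6g-6+2n$ in $\ub$, so the replacement does not affect $(\Gamma,\underline h,\underline\alpha)$. Moreover $\ub\cdot\underline h$ has the Gamma law of parameter $d$, and
\[
\Vol\cQ_{g,n}=2^{g+d+1}\,\frac{(4g-4+n)!}{(d-1)!}\,Z_{g,n}.
\]
After summing over its height, each edge carries the measure
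\[
m(db)=\frac{b\,db}{2(e^b-1)} .
\]

We need two results on volumes. By~\cite{AEZ}, $\Vol\cQ_{0,n}=2\pi^2(\pi^2/2)^{n-4}$. With $Z_{0,3}=1$ and $F(x)=\sum_{n\ge3}Z_{0,n}x^n/n!$, this reads
\begin{equation}\label{eq:AEZ}
F'''(x)=(1-x/x_c)^{-1/2},\qquad x_c=2/\pi^2 .
\end{equation}
By~\cite[Theorem~1.4]{CMS}, $\Vol\cQ_{g,n}$ is equivalent to a positive constant times $n^{g/2}(\pi^2/2)^n$ for fixed $g$. This reads
\begin{equation}\label{eq:CMS}
Z_{g,n}/n!\sim C_g\,n^{(5g-7)/2}\,x_c^{-n},\qquad C_g>0 .
\end{equation}

\subsection{Cores and cascades}

We use the poles $1,2,3$ as base points. A \emph{disc} of $\Gamma$ is a side of a separating edge which has genus $0$ and contains at most one of these three poles. Two discs are nested or disjoint.

\begin{defi}
The \emph{core} $C$ of $\Gamma$ is obtained by removing all discs, with their bounding edges, and all legs other than $1,2,3$. If the pole $i\le3$ lies in a maximal disc $D_i$, the edge bounding $D_i$ is kept as the leg $i$ of $C$.
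\end{defi}

The possible cores are the stable graphs of genus $g$ with three legs, with edges subdivided by any number of bivalent vertices of genus $0$. For $g=0$ the core is a single vertex. We fix one representative of each isomorphism class, and identify $C$ with it by a uniformly chosen isomorphism.

Discs receive \emph{addresses}. The maximal discs are the \emph{roots}. They are $D_1,D_2,D_3$ and, for each vertex $w$ of $C$ and each $j\ge1$, the $j$-th widest of the other maximal discs attached to $w$. If $v$ is the address of a disc, then $vj$ is the address of its $j$-th widest maximal proper subdisc. Let $b_v$ and $\alpha_v$ be the width and the relative area of the cylinder bounding the disc $v$. Let $\bn_v$ be the number of poles in the disc, and $s_v$ the number of singularities on its outermost layer. These numbers are $0$ if there is no disc with address $v$.

Define the constants
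\[
c_0=8\pi^{-11/6}\,|\Ai'(0)|,\qquad c_1=\frac{\Ai(0)}{2\pi^{4/3}\,|\Ai'(0)|}.
\]
Consider the centered L\'evy process without Gaussian part and with L\'evy measure $c_0\,\xi^{-13/6}d\xi$ on $(0,\infty)$. It is stable of index $7/6$. Let $\tau$ be its hitting time of $-1$, and let $J_1\ge J_2\ge\cdots$ be its jumps before $\tau$. Let $\mathcal L$ be the law of $(\tau/4,(J_j)_j)$, biased by the factor $\tau^{-1}/\EE[\tau^{-1}]$. Under $\mathcal L$ one has~\cite{CCM}
\begin{equation}\label{eq:biggins}
\EE\sum_jJ_j^{\theta}=\frac1{2\sin\pi(\theta-7/6)},\qquad 7/6<\theta<13/6 .
\end{equation}
This equals $1$ for $\theta=4/3$ and $1/2$ for $\theta=5/3$.

\begin{defi}
Take independent variables $(t^v,(J^v_j)_j)$ of law $\mathcal L$, indexed by the finite words $v$ in positive integers. The \emph{$7/6$-stable cascade} started from $\xi$ is the family $(\xi_v,M_v,t_v)_v$ given by
\[
\xi_\emptyset=\xi,\qquad \xi_{vj}=\xi_vJ^v_j,\qquad t_v=\xi_v^{7/6}t^v,\qquad M_v=c_1\lim_{k\to\infty}\sum_{|v'|=k}\xi_{vv'}^{4/3}.
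\]
The limit is that of a non-negative martingale. We call $M_\emptyset$ the \emph{mass} of the cascade.
\end{defi}

\subsection{Statements}

Let $\cX_n$ consist of the core $C$, the numbers $2n^{1/4}\alpha_e$ and $s_w/(2n^{7/8})$ for its edges $e$ and vertices $w$, and the triples
\[
\Big(2n^{1/4}\alpha_v,\ \frac{\bn_v}{n},\ \frac{s_v}{2n^{7/8}}\Big)
\]
for all addresses $v$. For a given core we use the space of families tending to zero at infinity, with the supremum norm. We then take the disjoint union over all cores.

\begin{Theorem}\label{thm:A}
For each $g\ge0$, the variable $\cX_n$ converges in law as $n\to\infty$. Denote by $(\xi_v,M_v,t_v)$ the limits of the triples.
\begin{enumerate}
\item Every possible core has positive limiting probability.
\item Almost surely all coordinates of the limit are positive, and the masses $M_v$ of the roots add up to $1$.
\item Condition on the core, on its coordinates, and on the pairs $(\xi_v,M_v)$ of all roots. Then the families above the roots are independent. The family above $v$ is the $7/6$-stable cascade started from $\xi_v$ and conditioned to have mass $M_v$.
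\end{enumerate}
\end{Theorem}

The proof also determines the law of the core and of the roots. For $j=0,1$ put
\[
\cE_j(\beta,a)=\int_\R(-i\tanh t)^j\,e^{i\beta(t-a\tanh t)}\frac{dt}{\cosh^2t}.
\]

\begin{Theorem}\label{thm:B}
Fix $g\ge0$ and let $n\to\infty$.
\begin{enumerate}
\item Let $K$ be the number of cylinders. Then $(K-\kappa n)/\sqrt n$ converges in law, jointly with $\cX_n$, to a centered Gaussian variable of variance $\sigma^2>0$, independent of the limit of $\cX_n$. The constants $\kappa$ and $\sigma$ do not depend on $g$, and
\begin{equation}\label{eq:kappa}
\kappa=\frac1{\pi^2}\int_0^\infty(1-e^{-\pi\beta})\,\cE_1(\beta,1)\big(\cE_0(\beta,1)+\beta\cE_1(\beta,1)\big)\frac{d\beta}{\beta^2}>0 .
\end{equation}
\item The decreasing sequence of relative areas of the cylinders, multiplied by $n^{1/4}$, converges in law to a sequence of positive random variables. For fixed $k$, the $k$ largest cylinders have height one with probability tending to $1$.
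\item The decreasing sequence of numbers of singularities on the layers, divided by $n^{7/8}$, converges in law to a sequence of positive random variables.
\item The distance in $\Gamma$ between the poles $1$ and $2$, divided by $\log n$, tends to $\sqrt3/(2\pi)$ in probability.
\end{enumerate}
\end{Theorem}

A rough quadrature gives $\kappa\approx0.2$. Sections~\ref{sec:counting} to~\ref{sec:global} prove these two theorems.

\begin{Convention}
We write $\br b=1+b$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to positive constants, and $o_{\PP}$, $O_{\PP}$ denote estimates in probability. A subscript $c$ on a generating function means evaluation at $x=x_c$.
\end{Convention}

\section{Counting square-tiled discs}\label{sec:counting}

\subsection{Counting functions for one layer}

Put $I(b,r)=I_0(b\sqrt r)=\sum_d(b^2r/4)^d/d!^2$. For a measure $\mu$ on $[0,\infty)$ define
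\begin{equation}\label{eq:Gdef}
G_{g,k}[\mu](\ub)=\sum_{T\ge0}\frac1{T!}\int N_{g,k+T}(\ub,b'_1,\dots,b'_T)\prod_j\mu(db'_j),\qquad \Phi(r)=\int I(b,r)\,\mu(db).
\end{equation}
Let $U$ be the smallest non-negative solution of $\Phi(U)=U$. The next lemma is classical~\cite{IZ}.

\begin{lemma}\label{lem:layer}
If $U$ exists, then
\begin{equation}\label{eq:G012}
G_{0,1}(b)=\int_0^UI(b,r)\big(\Phi(r)-r\big)dr,\qquad G_{0,2}(b,b')=\int_0^UI(b,r)I(b',r)\,dr .
\end{equation}
If moreover $\Phi'(U)<1$ and $2g-2+k>0$, then $G_{g,k}$ is the finite sum
\begin{equation}\label{eq:IZ}
G_{g,k}(\ub)=\sum_{l\ge0}\frac1{l!}\sum_{d_i\ge0,\ e_j\ge2}\br{\tau_{d_1}\cdots\tau_{d_k}\tau_{e_1}\cdots\tau_{e_l}}_g\,
\frac{\prod_i\partial_r^{d_i}I(b_i,U)\prod_j\Phi^{(e_j)}(U)}{(1-\Phi'(U))^{2g-2+k+l}} .
\end{equation}
These identities also hold for formal series in $\mu$.
\end{lemma}

\begin{proof}
Replace $\mu$ by $s\mu$ and work with series in $s$. In genus zero, $N_{0,k}=\partial_r^{k-3}\prod_iI(b_i,r)|_{r=0}$, so the formula for $G_{0,2}$ is Lagrange inversion. The two sides of the formula for $G_{0,1}$ then have the same derivative in $s$, and both vanish at $s=0$.

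In the stable case, each insertion $\tau_d$ in~\eqref{eq:Gdef} is weighted by $\partial_r^dI(b_i,0)$ or by $\Phi^{(d)}(0)$. The string equation says that the sum is unchanged when the functions $I(b_i,r)$ and $\Phi(r)-r$ are translated in $r$ simultaneously. Translating by $U$ removes the insertions of $\tau_0$ coming from $\Phi$. The dilaton equation sums those of $\tau_1$, which gives~\eqref{eq:IZ}.

The series $U(s)$ has non-negative coefficients and converges at $s=1$ to the smallest solution. The numerical identities follow by monotone convergence.
\end{proof}

\subsection{Discs and annuli}

Let $W(b)$ be the exponential generating function, in the variable $x$ marking poles, of stable trees of genus $0$ with one additional leg of width $b$. Vertices have the weights $N_{0,k}$ and edges the weight $m$. Let $A(b,b')$ be the same function with two additional legs. Decomposing at the vertex carrying the additional leg, or along the path between the two legs, we get
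\begin{equation}\label{eq:gasket}
\mu_x=x\,\delta_0+W\,m,\qquad W=G_{0,1}[\mu_x],\qquad A=G+GmG+GmGmG+\cdots
\end{equation}
Here $\delta_0$ is the Dirac mass at $0$, $G=G_{0,2}[\mu_x]$, and the kernels are composed by integrating against $m$. Unless stated otherwise, $\Phi$ and $U$ now refer to $\mu_x$. Put
\[
\Psi(b)=\partial_xW(b)=A(b,0),\qquad u=\Psi(0)=F''(x),\qquad \varphi(b)=\partial_u\Psi(b).
\]
We also write
\[
\delta=1-x/x_c,\qquad a=1-\sqrt\delta,\qquad \beta=b/\pi .
\]
By~\eqref{eq:AEZ}, $u=4a/\pi^2$ and $dx/du=1-a$.

\begin{Theorem}\label{thm:exact}
The series $W,\Psi,A,U$ converge for $|x|\le x_c$, and
\begin{gather}
4u\,\partial_u^2\Psi=b^2(1-a)\Psi,\label{eq:ODE}\\
A(b,b')=\int_0^u\varphi(b)\varphi(b')\,du=\frac{b^2\Psi(b)\varphi(b')-b'^2\varphi(b)\Psi(b')}{b^2-b'^2},\label{eq:annulus}\\
\Psi=u\,\frac{\sinh(b/2)}{b}\,\cE_0(\beta,a),\qquad W=\frac4{b^2}(u\varphi-\Psi)=\pi u^2\,\frac{\sinh(b/2)}{b^2}\,\cE_1(\beta,a),\label{eq:disc}\\
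\sqrt U=\frac1\pi\int_0^a\sqrt{\frac{1-s}{s}}\,ds,\qquad 1-\Phi'(U)=(u/U)^{3/4}\,\delta^{1/8}.\label{eq:U}
\end{gather}
\end{Theorem}

\begin{proof}
We first work with formal series whose coefficients are polynomials in the squared widths. Since $U=x+O(x^2)$, we may take $U$ as the variable. Write $I=I(\cdot,U)$ and $\tilde I=4U\partial_UI$. Bessel's equation is $\partial_U\tilde I=b^2I$. With~\eqref{eq:G012} it gives
\[
\partial_UG=I(b)I(b'),\qquad (b^2-b'^2)\,G=\tilde I(b)I(b')-I(b)\tilde I(b').
\]
Put $Q=I+AmI$ and $\tilde Q=\tilde I+Am\tilde I$. To each chain $GmG\cdots mG$ in~\eqref{eq:gasket}, apply the Leibniz rule, or write $b^2-b'^2$ as a telescoping sum along the chain. We obtain
\begin{gather*}
\partial_UA=Q(b)Q(b'),\qquad (b^2-b'^2)\,A=\tilde Q(b)Q(b')-Q(b)\tilde Q(b'),\\
\partial_UQ=\frac{\tilde Q}{4U}+Q\int IQ\,dm .
\end{gather*}
Let $q=Q(0)$. Setting $b'=0$ gives $du/dU=q^2$, $\varphi=Q/q$ and $b^2\Psi=q\tilde Q-\tilde Q(0)Q$. This proves~\eqref{eq:annulus}. It also gives $\partial_U\varphi=b^2\Psi/(4Uq^2)$, that is,
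\begin{equation}\label{eq:string}
\partial_u^2\Psi=\frac{b^2\Psi}{4Uq^4}.
\end{equation}

To identify $Uq^4$ we extract the coefficient of $b^2$. By the dilaton equation, the coefficient of $b^2$ in $N_{0,k+1}(b,\ub')$ is $\frac{k-2}4N_{0,k}(\ub')$. In a tree with $n$ legs the numbers $n_v-2$ add up to $n-2$. So the coefficient of $b^2$ is $(xF'-2F)/4$ in $W$, then $(xu-F')/4$ in $\Psi$, and $x/4$ in $\varphi$. Since $\Psi(0)=u$, equation~\eqref{eq:string} yields
\[
\frac{u}{Uq^4}=\frac{dx}{du}=1-a .
\]
This proves~\eqref{eq:ODE}. It also gives $(dU/du)^2=U(1-a)/u$, which integrates to the first formula in~\eqref{eq:U}. Differentiating $\Phi(U)=U$ in $x$ gives $(1-\Phi'(U))\,dU/dx=1+\int I\Psi\,dm=q$. Thus $1-\Phi'(U)=q^3(1-a)$, which is the second formula.

The function $(4/b^2)(u\varphi-\Psi)$ vanishes at $u=0$, and its $u$-derivative is $(1-a)\Psi$. It therefore equals $W$. Next,
\[
\partial_a^2(a\cE_0)-\beta^2(1-a)\cE_0=i\beta\int_\R\frac{d}{dt}\Big(\frac{e^{i\beta(t-a\tanh t)}}{\cosh^2t}\Big)dt=0,
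\qquad \cE_0(\beta,0)=\frac{b}{\sinh(b/2)} .
\]
Equation~\eqref{eq:ODE} has a unique series solution of the form $u+O(u^2)$. This gives the formula for $\Psi$. The formula for $W$ follows from $\partial_a\cE_0=\beta\cE_1$.

Finally, $W,\Psi,A,U$ have non-negative coefficients in $x$, and the expressions just found are analytic and bounded for $|x|<x_c$. Hence the series converge on the closed disc.
\end{proof}

By monotone convergence, \eqref{eq:gasket} holds at $x_c$, and~\eqref{eq:U} gives
\begin{equation}\label{eq:crit}
U_c=\tfrac14,\qquad \Phi_c(\tfrac14)=\tfrac14,\qquad \Phi_c'(\tfrac14)=1 .
\end{equation}

\section{Counting functions at the critical point}\label{sec:critical}

\subsection{Airy asymptotics}

The next lemma is proved in Appendix~\ref{app:airy}.

\begin{lemma}\label{lem:airy}
Let $a=1-z\beta^{-2/3}$ with $|\Im z|\le\Re z$, and let $j\in\{0,1\}$. As $\beta\to\infty$,
\[
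\beta^{(j+1)/3}\cE_j(\beta,a)\longrightarrow2\pi(-1)^j\Ai^{(j)}(z)
\]
locally uniformly in $z$. There are $c,\eps_0>0$ such that the left side is $O(e^{-c|z|^{3/2}})$, uniformly for large $\beta$ and $|1-a|\le\eps_0$.
\end{lemma}

With~\eqref{eq:disc} this gives, as $b\to\infty$,
\begin{equation}\label{eq:asym}
\frac{W_c(b)}{e^{b/2}}\sim\frac{16\,|\Ai'(0)|}{\pi^{4/3}\,b^{8/3}},\qquad
\frac{\Psi_c(b)}{e^{b/2}}\sim\frac{4\Ai(0)}{\pi^{2/3}\,b^{4/3}},\qquad
\frac{\varphi_c(b)}{e^{b/2}}\sim\frac{\pi^{2/3}|\Ai'(0)|}{b^{2/3}} .
\end{equation}
These functions are positive and continuous, so the corresponding two-sided bounds with $\br b$ hold for all $b\ge0$. We also have $m(db)\asymp\br be^{-b}db$. Recall that
\begin{equation}\label{eq:bessel}
\partial_r^dI(b,r)\sim\Big(\frac b{2\sqrt r}\Big)^d\frac{e^{b\sqrt r}}{(2\pi b\sqrt r)^{1/2}}\qquad(b\to\infty),
\end{equation}
locally uniformly in $r>0$. In particular, the density of $I(b,\frac14)\mu_c(db)$ is equivalent to $c_0b^{-13/6}$.

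Define
\[
R(b,b')=\frac{A_c(b,b')}{\Psi_c(b)\varphi_c(b')}.
\]
By~\eqref{eq:ODE}, $\varphi$ increases with $u$. The integral in~\eqref{eq:annulus} is therefore at most $\Psi_c(b)\varphi_c(b')$, and at most $\varphi_c(b)\Psi_c(b')$. For $b'\le b/2$, the second expression in~\eqref{eq:annulus} bounds $1-R$. We obtain, for all $b,b'$,
\begin{equation}\label{eq:R}
0\le R\le1,\qquad R\lesssim\big(\br b/\br{b'}\big)^{2/3},\qquad 1-R\lesssim\big(\br{b'}/\br b\big)^{4/3}.
\end{equation}

The \emph{critical disc} of width $b$ is the random tree obtained by dividing the terms of $W_c(b)$ by their sum. Its law is denoted by $\PP^b$, and its number of poles by $\bn$.

\begin{prop}\label{prop:LLT}
There is a bounded continuous probability density $p$ on $\R$, supported on $[0,\infty)$, with Laplace transform $\Ai'(\pi^{-2/3}\sqrt\lambda)/\Ai'(0)$, and
\[
\sup_j\big|b^{4/3}\,\PP^b(\bn=j)-p(jb^{-4/3})\big|\longrightarrow0\qquad(b\to\infty).
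\]
Moreover $\EE^b\bn\sim c_1b^{4/3}$, and the laws of $\bn/\br b^{4/3}$, $b\ge0$, are uniformly integrable.
\end{prop}

\begin{proof}
The characteristic function of $\bn/b^{4/3}$ at $\theta$ is $W(b)/W_c(b)$, taken at $x=x_c\exp(i\theta b^{-4/3})$. On the circle $|x|=x_c$ we have $|\Im(1-a)|\le\Re(1-a)$. By Lemma~\ref{lem:airy}, the characteristic function tends to $\Ai'(\pi^{-2/3}\sqrt{-i\theta})/\Ai'(0)$, and it is $O(e^{-c'|\theta|^{3/4}})$ as long as $|1-a|\le\eps_0$.

On the rest of the circle, $|U|$ is bounded away from $1/4$, because the series $U=x+\pi^2x^2/24+\cdots$ has non-negative coefficients. There~\eqref{eq:G012} gives $|W(b)|\le I(b,|U|)$, which is exponentially smaller than $W_c(b)$. Fourier inversion proves the first claim.

The mean is $x_c\Psi_c(b)/W_c(b)\sim c_1b^{4/3}$. Since $\Ai'(z)=\Ai'(0)+\Ai(0)z^2/2+O(z^3)$, the mean of $p$ is also $c_1$. Convergence in law together with convergence of the means gives uniform integrability as $b\to\infty$. The same argument applies when $b$ tends to a finite limit.
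\end{proof}

\subsection{Scaling limit of one layer}

Divide the terms of $G_{g,k}[\mu_x](\ub)$ in~\eqref{eq:Gdef} by their sum. This defines a \emph{random layer}: a number $T$ of faces, with widths that we rank as $b'_1\ge b'_2\ge\cdots$. The faces of width $0$ are poles, and the others bound discs. We set $b'_j=0$ for $j>T$; sums over the faces always stop at $T$.

\begin{prop}\label{prop:layer}
Let $k\ge1$, $L\to\infty$ and $b_i/L\to\xi_i>0$ for $1\le i\le k$. Take $x=x_c$ if $(g,k)=(0,1)$, and $\delta=L^{-4/3}$ otherwise. Put $\omega=(10g-10+2k)/3$.
\begin{enumerate}
\item $L^{-\omega}e^{-\sum b_i/2}\,G_{g,k}[\mu_x](\ub)$ tends to a positive limit depending only on the $\xi_i$.
\item The pair $\big(T/L^{7/6},(b'_j/L)_j\big)$ converges in law in $\R\times\ell^{4/3}$. The limit depends only on the $\xi_i$, and all its coordinates are almost surely positive.
\item For $(g,k)=(0,1)$ and $\xi_1=1$, the limit is $\mathcal L$.
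\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda\ge0$, and let $f$ be measurable with $0\le f(\xi)\lesssim\xi^{4/3}$. Put $\hat\mu=e^{-\lambda L^{-7/6}-f(b/L)}\mu_x$, with associated $\hat\Phi$ and $\hat U$. Then
\begin{equation}\label{eq:laplace}
\EE\exp\Big(-\lambda TL^{-7/6}-\sum_jf(b'_j/L)\Big)=\frac{G_{g,k}[\hat\mu](\ub)}{G_{g,k}[\mu_x](\ub)} .
\end{equation}
The density $w_L=d\mu_x/d\mu_c$ equals $1-\delta$ at $0$ and $\EE^b(1-\delta)^{\bn}$ at $b>0$. So $0\le1-w_L(b)\lesssim(\br b/L)^{4/3}$, and $w_L(L\xi)\to w(\xi)$. Here $w=1$ if $x=x_c$, and $w(\xi)=\Ai'((\xi/\pi)^{2/3})/\Ai'(0)\in(0,1)$ otherwise.

Put $r=\frac14-y/L$ and $H_L(y)=L^{7/6}(\hat\Phi(r)-r)$. We claim that, locally uniformly in $\Re y>0$,
\begin{equation}\label{eq:H}
H_L(y)\longrightarrow H(y)=c_0\int_0^\infty\big(w(\xi)e^{-f(\xi)-y\xi}-1+y\xi\big)\frac{d\xi}{\xi^{13/6}}-\frac\lambda4 .
\end{equation}
For $\lambda=0$, the equalities~\eqref{eq:crit} give
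\[
\hat\Phi(r)-r=\int\Big(w_L(b)e^{-f(b/L)}I(b,r)-I(b,\tfrac14)+\frac yL\,\partial_rI(b,\tfrac14)\Big)\mu_c(db).
\]
For large $L$ we have $|r|\le\frac14$. By Taylor's formula and~\eqref{eq:bessel}, the integrand is then $O(I(b,\frac14)\min(\xi,\xi^{4/3}))$, where $\xi=\br b/L$. The function $\min(\xi,\xi^{4/3})\xi^{-13/6}$ is integrable, so dominated convergence proves~\eqref{eq:H}. The factor $e^{-\lambda L^{-7/6}}$ adds $-\lambda/4$. The same computation with $f=0$, $\lambda=0$ and $x=x_c$ gives
\begin{equation}\label{eq:Phic}
\Phi_c(r)-r\asymp(\tfrac14-r)^{7/6},\qquad0\le r\le\tfrac14 .
\end{equation}

The function $H$ is strictly convex on $[0,\infty)$ and tends to $+\infty$. Unless $\hat\mu=\mu_c$, we have $H(0)<0$, so $H$ has a unique positive zero $y_0$, and $H'(y_0)>0$. Since $\hat\Phi$ is convex, $\hat U=\frac14-(y_0+o(1))/L$. The derivatives in~\eqref{eq:H} converge by analyticity. Hence, for $e\ge2$,
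\begin{gather*}
1-\hat\Phi'(\hat U)\sim L^{-1/6}H'(y_0),\qquad \hat\Phi^{(e)}(\hat U)\sim L^{e-7/6}|H^{(e)}(y_0)|,\\
\partial_r^dI(b_i,\hat U)\sim\pi^{-1/2}\,b_i^{d-1/2}\exp(b_i/2-\xi_iy_0).
\end{gather*}
Every non-zero term of~\eqref{eq:IZ} satisfies $\sum d_i+\sum(e_j-1)=3g-3+k$. It is therefore equivalent to a positive constant times $L^\omega e^{\sum b_i/2}$. In the two unstable cases we substitute $r=\frac14-y/L$ in~\eqref{eq:G012}, with domination by~\eqref{eq:bessel} and~\eqref{eq:Phic}. The limits of $L^{-\omega}e^{-\sum b_i/2}G_{0,k}[\hat\mu]$ for $k=1,2$ are
\begin{equation}\label{eq:unstable}
\frac1{\sqrt{\pi\xi_1}}\int_{y_0}^\infty e^{-\xi_1y}H(y)\,dy
\qquad\text{and}\qquad
\frac{e^{-(\xi_1+\xi_2)y_0}}{\pi\sqrt{\xi_1\xi_2}\,(\xi_1+\xi_2)} .
\end{equation}
The first formula also holds for $\hat\mu=\mu_c$, with $y_0=0$. This proves (1) and the convergence of~\eqref{eq:laplace}.

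The limit of~\eqref{eq:laplace} tends to $1$ when $\lambda\to0$ and $f\to0$ pointwise under a fixed bound $f\lesssim\xi^{4/3}$. Applying this to $\eps\xi^{4/3}$ and to $\xi^{4/3}\mathbf 1_{\xi\le\eps}$ gives tightness in $\R\times\ell^{4/3}$, hence convergence in law. If $\lambda\to\infty$, or if $f=\mathbf 1_{[\eps,1]}$ with $\eps\to0$, then $y_0\to\infty$. Meanwhile $1/H'(y_0)$ and the $H^{(e)}(y_0)$, $e\ge2$, stay bounded, so the limit of~\eqref{eq:laplace} tends to $0$. Thus the limit of $T/L^{7/6}$ is positive, and infinitely many limiting widths are positive. This proves (2).

For (3), let $S$ be the L\'evy process of section~\ref{sec:results}. Since $H(y_0)=0$, the process
\[
\exp\Big(-y_0S_t-\sum_{s\le t}f(S_s-S_{s-})-\lambda t/4\Big)
\]
is a martingale, and it is bounded up to time $\tau$. Hence $\EE\,e^{-\sum f(J_j)-\lambda\tau/4}=e^{-y_0}$. Integrate this with respect to $\lambda/4$, from its given value to infinity, using $y_0$ as the variable. We get
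\[
\EE\big[\tau^{-1}e^{-\sum f(J_j)-\lambda\tau/4}\big]=\int_{y_0}^\infty e^{-y}H'(y)\,dy=\int_{y_0}^\infty e^{-y}H(y)\,dy .
\]
Comparison with~\eqref{eq:unstable} proves (3).
\end{proof}

\section{Random discs}\label{sec:discs}

The outermost layer of a critical disc is a random layer of type $(0,1)$. Given this layer, its faces of positive width contain independent critical discs. Each vertex $v$ has a number $T_v$ of faces and a width $b_v$, that of the cylinder around it. The expected number of vertices with width in $db'$, apart from the outermost one, is
\begin{equation}\label{eq:intensity}
\frac{A_c(b,b')W_c(b')}{W_c(b)}\,m(db')=\EE^b[\bn]\,R(b,b')\,\varpi(db'),\qquad \varpi=\frac{\varphi_cW_c\,m}{x_c}.
\end{equation}
We have $\varpi(db)\asymp\br b^{-7/3}db$. We define $\kappa$ as the total mass of $\varpi$. Substituting~\eqref{eq:disc} gives~\eqref{eq:kappa}.

\subsection{Moment estimates}

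\begin{lemma}\label{lem:tails}
For $y\ge1$, the probability under $\PP^b$ that some vertex has $b_v\ge y$ or $T_v\ge y^{7/6}$ is $O((\br b/y)^2)$.
\end{lemma}

\begin{proof}
Let $U_s$ be the root associated with $s\mu_c$, for $s<1$. It is convex in $s$, and $\frac14-U_s\lesssim(1-s)^{6/7}$ by~\eqref{eq:Phic}. Thus $\partial_sU_s\lesssim(1-s)^{-1/7}$. For the outermost layer, differentiating~\eqref{eq:G012} twice gives
\[
\EE^b\big[T(T-1)s^{T-2}\big]=\frac{I(b,U_s)\,\Phi_c(U_s)\,\partial_sU_s}{W_c(b)}\lesssim\br b^{13/6}(1-s)^{-1/7}.
\]
Taking $s=1-1/t$ bounds $\PP^b(t\le T<2t)$ by $O(\br b^{13/6}t^{-13/7})$. Hence $\PP^b(T\ge y^{7/6})\lesssim(\br b/y)^{13/6}$. By~\eqref{eq:R}, the measure~\eqref{eq:intensity} is $O(\br b^2\br{b'}^{-3})\,db'$. Its integral against $\min(1,(\br{b'}/y)^{13/6})$ is $O((\br b/y)^2)$.
\end{proof}

Let $K$ be the number of vertices of the disc, which is the number of its cylinders including the bounding one. Note that $K\le\bn$. Put
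\[
X=K-\kappa\bn,\qquad \chi(b)=\EE^bX\quad(b>0),\qquad\chi(0)=-\kappa .
\]
For each vertex $v$, let $\Delta_v=1+\sum_j\chi(b'_j)-\chi(b_v)$, where the sum runs over its faces. Given $b_v$, this variable is centered, and
\begin{equation}\label{eq:mart}
X-\chi(b)=\sum_v\Delta_v .
\end{equation}
Let $V(b)$ be the variance of $\Delta_v$ given $b_v=b$, and let $\Theta(r)=\int I(b,r)\chi(b)\,\mu_c(db)$.

\begin{lemma}\label{lem:var}
We have $|\chi(b)|\lesssim\log(2+b)$, $|\Theta(r)|\lesssim|\frac14-r|$ for $|r|\le\frac14$, and $0<V(b)\lesssim\br b^{7/6}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:intensity}, $\chi(b)=1-\EE^b[\bn]\int(1-R(b,b'))\,\varpi(db')$. The first bound follows from~\eqref{eq:R}. It implies that $\Theta'$ is bounded for $|r|\le\frac14$.

The mean measure of the faces of the outermost layer is $G_{0,2}(b,b')\mu_c(db')/W_c(b)$. Hence
\[
\chi(b)-1=\frac1{W_c(b)}\int_0^{1/4}I(b,r)\Theta(r)\,dr .
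\]
If $\Theta(\frac14)\ne0$, the right side has order $b^{7/6}$, contradicting the first bound. This proves the second bound. The same mean measure gives $\EE^b\sum_j\chi(b'_j)^2\lesssim\br b^{7/6}$.

For $s<1$, formula~\eqref{eq:IZ} for $G_{0,3}[s\mu_c]$ gives
\[
\EE^b\Big[s^T\sum_{i\ne j}\chi(b'_i)\chi(b'_j)\Big]=\frac{s^2\,I(b,U_s)\,\Theta(U_s)^2}{W_c(b)\,(1-s\Phi_c'(U_s))}.
\]
Since $1-s\Phi_c'(U_s)\gtrsim\frac14-U_s$, this tends to $0$ as $s\to1$. By monotone convergence, $\EE^b(\sum_j\chi(b'_j))^2=\EE^b\sum_j\chi(b'_j)^2$, which bounds $V$. Finally, the faces are exactly two poles with positive probability, and exactly three poles with positive probability. So $V>0$.
\end{proof}

We define $\sigma^2=\int V\,d\varpi$. It is positive and finite.

\subsection{Convergence to the cascade}

\begin{prop}\label{prop:forest}
Let $L\to\infty$. Consider $o(L^{4/3})$ independent critical discs, whose widths satisfy $(b_i/L)_i\to(\xi_i)_i$ in $\ell^{4/3}$. The following convergences in law hold jointly.
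\begin{enumerate}
\item The family $(b_v/L,\ \bn_v/L^{4/3},\ T_v/L^{7/6})_v$, over all addresses in all discs, converges for the supremum norm to a family of independent cascades started from the $\xi_i$.
\item $L^{-4/3}\sum_i\bn_i$ converges to the sum $M$ of their masses.
\item $L^{-2/3}\sum_i(X_i-\chi(b_i))$ converges to $\sigma\sqrt M\,\mathcal N$, where $\mathcal N$ is a standard Gaussian variable independent of the cascades.
\end{enumerate}
\end{prop}

In particular, the mass of the cascade started from $1$ has the density $p$.

\begin{proof}
The given discs form generation $0$. Let $\cF_k$ be generated by the layers of generation less than $k$. Sums over addresses involve only existing discs.

\emph{Step 1: finitely many generations.} Fix $k$. The rescaled $b_v$ and $T_v$ converge in finite-dimensional distributions. Moreover, for each $\eps>0$ there is a finite set of addresses outside which $\sum_{|v|\le k}\br{b_v}^{4/3}\le\eps L^{4/3}$, with probability at least $1-\eps$ for large $L$. Finally, the layers of generation less than $k$ carry $o_\PP(L^{4/3})$ poles.

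These three facts follow by induction on $k$. To finitely many discs of width of order $L$ we apply Proposition~\ref{prop:layer}. For the others we use Markov's inequality: since $\EE^b\bn\asymp\br b^{4/3}$, the sum of $\br{b_v}^{4/3}$ over any one generation of a disc of width $b$ has mean $O(\br b^{4/3})$. As a consequence, if $\psi$ is bounded on bounded sets and $\psi(b)=o(b^{4/3})$, then
\begin{equation}\label{eq:negl}
\sum_{|v|\le k}\psi(b_v)=o_\PP(L^{4/3}).
\end{equation}

By~\eqref{eq:biggins} with $\theta=5/3$, $\max_{|v|=k}\xi_v\to0$ in probability as $k\to\infty$. We may therefore let $k=k(L)\to\infty$ so slowly that the above $o_\PP$ estimates remain true, for the countably many $\psi$ used below, and that
\begin{equation}\label{eq:fine}
\max_{|v|=k}\br{b_v}=o_\PP(L),\qquad\sum_{|v|=k}\br{b_v}^{4/3}=O_\PP(L^{4/3}).
\end{equation}
We may also assume that the sum of $c_1(b_v/L)^{4/3}$ over the descendants in generation $k$ of any fixed address converges to the mass of this address, jointly with the other variables.

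\emph{Step 2: laws of large numbers.} Let $Y_v$, $|v|=k$, be a function of the disc $v$ with $|Y_v|\le\bn_v$. Then
\begin{equation}\label{eq:LLN}
\sum_{|v|=k}\big(Y_v-\EE[Y_v\mid\cF_k]\big)=o_\PP(L^{4/3}).
\end{equation}
Indeed, truncate $Y_v$ at $B\br{b_v}^{4/3}$. The truncated sum has conditional variance $o_\PP(L^{8/3})$ by~\eqref{eq:fine}. By uniform integrability, the remainders have conditional $L^1$-norms at most $\eps(B)\br{b_v}^{4/3}$, where $\eps(B)\to0$ as $B\to\infty$.

With $Y_v=\bn_v$, we obtain the finite-dimensional convergence in (1). It implies (2), since the discs of large index contain few poles on average. We also see that all these rescaled variables are within $o_\PP(1)$ of $\cF_k$-measurable ones.

Next, if $0\le f(b)\lesssim\br b^{7/6}$, then
\begin{equation}\label{eq:additive}
\sum_vf(b_v)=\Big(\int f\,d\varpi\Big)\sum_i\bn_i+o_\PP(L^{4/3}).
\end{equation}
For bounded $f$ this follows from~\eqref{eq:LLN} and~\eqref{eq:negl}, because $\EE^b\sum_vf(b_v)=\EE^b[\bn]\,(\int f\,d\varpi+o(1))$ by~\eqref{eq:intensity} and~\eqref{eq:R}. The general case follows by truncation, since $R\le1$ and $f$ is $\varpi$-integrable.

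\emph{Step 3: the Gaussian limit.} Reveal the layers one at a time, generation by generation. By~\eqref{eq:mart}, the sum in (3) is a sum of martingale differences $\Delta_v$ with conditional variances $V(b_v)$. The generations before $k$ contribute $o_\PP(L^{2/3})$, by~\eqref{eq:negl} with $\psi=V$. By~\eqref{eq:additive}, the sum of the remaining conditional variances is $\sigma^2\sum_i\bn_i+o_\PP(L^{4/3})$. Up to an error of the same order, it is $\cF_k$-measurable.

For Lindeberg's condition, apply~\eqref{eq:additive} to $V_B(b)=\EE[\Delta_v^2\mathbf 1_{|\Delta_v|>B}\mid b_v=b]$, and note that $\int V_B\,d\varpi\to0$ as $B\to\infty$. The martingale central limit theorem~\cite[Chapter~3]{HH}, applied conditionally on $\cF_k$, now gives (3) and the joint convergence.

\emph{Step 4: the supremum norm.} Let $\mathcal S$ be the finite set of addresses with generation at most $k_0$ and all letters at most $l$. Let $\partial\mathcal S$ be the set of minimal addresses outside $\mathcal S$. Given the layers in $\mathcal S$, the discs in $\partial\mathcal S$ are independent critical discs. The mean of $\sum_{\partial\mathcal S}(\br{b_v}/L)^{4/3}$ is bounded. By Step 1, $\max_{\partial\mathcal S}\br{b_v}/L$ is small in probability if $k_0$, then $l$, then $L$ are large.

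Fix $\eps>0$. By Lemma~\ref{lem:tails} and uniform integrability, a disc of width $b$ contains a rescaled coordinate larger than $\eps$ with probability $o((\br b/L)^{4/3})$, as $\br b/L\to0$. By a union bound, all coordinates outside $\mathcal S$ are at most $\eps$ with probability close to $1$. This completes the proof of (1).
\end{proof}

\subsection{Depth of a pole}

\begin{prop}\label{prop:depth}
Let $D$ be the number of inner cylinders surrounding a uniformly chosen pole of a critical disc of width $b$. Then $D/\log b\to1/(\sqrt3\,\pi)$ in probability as $b\to\infty$.
\end{prop}

\begin{proof}
Since $\bn/\EE^b\bn$ converges in law to a positive variable, it suffices to prove this for the law biased by $\bn$. This law has partition function $\Psi_c(b)$. The mean measure of the widths of the surrounding cylinders is
\[
\gamma_b(db')=\frac{A_c(b,b')\Psi_c(b')}{\Psi_c(b)}\,m(db')=R(b,b')\,\varphi_c(b')\Psi_c(b')\,m(db').
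\]
By~\eqref{eq:asym}, the density of $\varphi_c\Psi_c\,m$ is equivalent to $c/b'$, where $c=2\Ai(0)|\Ai'(0)|=1/(\sqrt3\,\pi)$. By~\eqref{eq:R}, the mean $\bar D(b)$ of $D$ is equivalent to $c\log b$. Marking the outer one of two surrounding cylinders gives
\[
\EE\,D(D-1)=2\int\bar D(b')\,\gamma_b(db')\sim2c^2\int_1^b\log b'\,\frac{db'}{b'}=c^2\log^2b .
\]
Chebyshev's inequality concludes the proof.
\end{proof}

\section{Local to global}\label{sec:global}

We first let the number of poles be random. Put $\delta=L^{-4/3}$. Let $\tilde\PP$ be the mixture of the laws $\PP_n$, $n\ge3$, with weights proportional to $Z_{g,n}x^{n-3}/(n-3)!$. We write $\bn$ for the total number of poles. By~\eqref{eq:CMS}, the total weight is equivalent to a positive constant times $L^{(10g+2)/3}$, and
\begin{equation}\label{eq:gamma}
\delta^{-1}\,\tilde\PP(\bn=n)\longrightarrow\gamma(t)\qquad\text{if }\delta n\to t>0,
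\end{equation}
where $\gamma$ is the density of the Gamma law of parameter $(5g+1)/2$.

\subsection{The core}

The weight of a core $C$, with given widths of its edges and of its three legs, is
\begin{equation}\label{eq:core}
\frac1{|\Aut C|}\prod_wG_{g_w,k_w}[\mu_x](\ub_w)\prod_em(db_e)\prod_{i=1}^3(\delta_0+\Psi m)(db_i),
\end{equation}
where $k_w$ is the valency of $w$ in $C$. Given these data, the layers at the vertices of $C$ are independent random layers.

\begin{lemma}\label{lem:core}
Under $\tilde\PP$, the core and the widths of its edges and legs, divided by $L$, converge in law. Every core has positive limiting probability, and the limiting widths are positive.
\end{lemma}

\begin{proof}
Substitute $b=L\xi$ in~\eqref{eq:core}. The exponential factors cancel. A vertex contributes $L^\omega$ by Proposition~\ref{prop:layer}, an edge contributes $L^2$, and a leg contributes $L^{2/3}$ by Lemma~\ref{lem:airy}. For every core the exponents add up to $(10g+2)/3$. So the probability density converges, locally uniformly for positive $\xi$, to a positive function. It remains to prove tightness.

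Put $\xi=\br b/L$. By~\eqref{eq:IZ}, \eqref{eq:bessel} and the estimates in the proof of Proposition~\ref{prop:layer}, a stable vertex satisfies
\[
G_{g,k}[\mu_x](\ub)\lesssim L^\omega\prod_ie^{b_i/2}\varrho(\xi_i),\qquad \varrho(\xi)=\xi^{-1/2}e^{-c\xi},
\]
for some $c>0$. Fix one of the finitely many stable graphs with three legs, and sum over its subdivisions. Each of its edges then carries $m+mAm$. The geometric mean of the two upper bounds for $A_c$ gives $A(b,b')\lesssim e^{(b+b')/2}/(\br b\br{b'})$.

After removing the powers of $L$, we are left with the integrable bounds $\varrho(\xi)\xi^{-1/3}$ for a leg, $\varrho(\xi)^2\xi$ for an undivided edge, and $\varrho(\xi)\varrho(\xi')$ for a subdivided edge. The atom of a leg contributes $O(L^{-1/6})$. Hence the rescaled widths adjacent to stable vertices are tight in $(0,\infty)$.

Suppose that they lie in a compact subset of $(0,\infty)$. Marking an intermediate cylinder of width $b''$ on a subdivided edge replaces $A(b,b')$ by
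\[
A(b,b'')\,m(db'')\,A(b'',b')\lesssim e^{(b+b')/2}L^{-2}\min\big(\xi''^{-1/3},\xi''^{-5/3}\big)\,d\xi'',
\]
by~\eqref{eq:R}. This bound is integrable. So the number of intermediate cylinders and their rescaled widths are tight as well.
\end{proof}

Let $\cB$ consist of the core, its widths, and the layers at its vertices. By Lemma~\ref{lem:core} and Proposition~\ref{prop:layer}, $\cB$ converges in law after rescaling.

\begin{lemma}\label{lem:corechi}
Under $\tilde\PP$, the sum of $\chi(b'_j)$ over the faces of the layers of the core is $o_\PP(L^{2/3})$.
\end{lemma}

\begin{proof}
It suffices to treat one layer, with converging rescaled boundary widths. Repeat the proof of Proposition~\ref{prop:layer} with $\hat\mu=\exp(\pm L^{-2/3}\chi)\mu_x$. Compared with the case $\hat\mu=\mu_x$, the function $H_L$ changes by
\[
\pm L^{1/2}\Big(\Theta(r)-\int I(b,r)\chi(b)\big(1-w_L(b)\big)\mu_c(db)\Big)+O(L^{-1/6}).
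\]
By Lemma~\ref{lem:var}, $\Theta(r)=O(1/L)$ and the integral is $O(L^{-7/6}\log L)$. So the limit $H$ is unchanged. Hence $\EE\cosh(L^{-2/3}\sum_j\chi(b'_j))\to1$.
\end{proof}

\subsection{Fixing the number of poles}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
\emph{Step 1: a reference measure.} Define $\PP^*$ as follows. Sample $\cB$ as under $\tilde\PP$, fill in all roots with independent critical discs, and choose the pole $i\le3$ uniformly in $D_i$. Let $\Xi$ consist of the core, all widths divided by $L$, all numbers of poles divided by $L^{4/3}$, and all numbers of faces divided by $L^{7/6}$.

By Skorokhod's representation, we may assume that the rescaled $\cB$ converges almost surely, and apply Proposition~\ref{prop:forest} conditionally on it. Thus $\Xi$ converges under $\PP^*$. Under the limit $\PP^*_\infty$, given $\cB$, the families above the roots are independent cascades. Also $\delta\bn$ converges to the sum $M$ of their masses.

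Let $\bn_i$ be the number of poles in $D_i$, or $1$ if there is no such disc. Then
\[
\frac{d\tilde\PP}{d\PP^*}=\frac{\rho}{\EE^*[\rho\mid\cB]},\qquad \rho=(1-\delta)^{\bn}\,\delta^3\,\bn_1\bn_2\bn_3 .
\]
The variable $\rho$ is bounded, and it converges to $\rho_\infty=e^{-M}M_1M_2M_3>0$. Its conditional mean converges jointly with it. Hence $\Xi$ converges under $\tilde\PP$ too, to the law $\tilde\PP_\infty$ with density $\rho_\infty/\EE^*_\infty[\rho_\infty\mid\cB]$. By~\eqref{eq:gamma}, $M$ has the density $\gamma$ under $\tilde\PP_\infty$.

\emph{Step 2: conditioning.} Let $t>0$ and $\delta=t/n$. Let $v_j$ be the $j$-th widest root, other than the $D_i$, at the vertex of $C$ carrying the leg $1$. Let $\cO_j$ be the $\sigma$-field of everything except the interior of $v_j$, and let $\bn^j$ be the number of poles outside $v_j$. We have $\PP_n=\tilde\PP(\,\cdot\mid\bn=n)$. On the event that $v_j$ exists, the density of $\PP_n$ with respect to $\PP^*$ on $\cO_j$ is therefore
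\[
\Lambda_j=\frac{(1-\delta)^n\,\delta^3\,\bn_1\bn_2\bn_3}{\EE^*[\rho\mid\cB]}\cdot\frac{\PP^{b_{v_j}}(\bn=n-\bn^j)}{\tilde\PP(\bn=n)} .
\]
Put $\Lambda_j=0$ on the complementary event. By Proposition~\ref{prop:LLT} and~\eqref{eq:gamma}, $\Lambda_j$ converges in law under $\PP^*$, jointly with $\Xi$, to
\[
\Lambda_j^t=\frac{e^{-t}M_1M_2M_3}{\EE^*_\infty[\rho_\infty\mid\cB]}\cdot\frac{\xi_{v_j}^{-4/3}\,p\big((t-M^j)\,\xi_{v_j}^{-4/3}\big)}{\gamma(t)},\qquad M^j=M-M_{v_j}.
\]
Under $\PP^*_\infty$, the variable $M_{v_j}/\xi_{v_j}^{4/3}$ has density $p$ and is independent of $\cO_j$. By Fubini's theorem, for almost every $t$, the variable $\Lambda_j^t$ is the density of $\tilde\PP_\infty(\,\cdot\mid M=t)$ on $\cO_j$, for all $j$. Fix such a $t$. Then $\Lambda^t_j$ has mean $1$, while $\EE^*\Lambda_j\le1$. So the $\Lambda_j$ are uniformly integrable for each $j$, and $v_j$ exists with $\PP_n$-probability tending to $1$. This has two consequences.
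\begin{enumerate}
\item[(a)] If $\cO_j$-measurable variables converge under $\PP^*$ jointly with $\Xi$, then they converge under $\PP_n$, to their limit biased by $\Lambda_j^t$.
\item[(b)] For fixed $j$, events of $\cO_j$ with small $\PP^*$-probability have small $\PP_n$-probability, uniformly for large $n$.
\end{enumerate}

Any finite set of coordinates of $\Xi$ lies outside $v_j$ for large $j$. By (a), it converges under $\PP_n$ to its law under $\tilde\PP_\infty(\,\cdot\mid M=t)$. The event that some coordinate outside a given finite set exceeds $\eps$ is the union of an event of $\cO_1$ and an event of $\cO_2$. By (b), the convergence holds for the supremum norm.

Since $L=(n/t)^{3/4}$, a deterministic rescaling gives the convergence of the $b/n^{3/4}$, $\bn_v/n$ and $T/n^{7/8}$. Their limit cannot depend on $t$. It is therefore the law of the configuration under $\tilde\PP_\infty$, rescaled to total mass $1$. Properties (1) and (2) of Theorem~\ref{thm:A} follow. So does (3), because the density of $\tilde\PP_\infty$ depends only on $\cB$ and on the masses of the roots.

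\emph{Step 3: areas and layers.} Given the widths, the heights are independent, and $\PP_n(b_e(h_e-1)\ge y\mid\Gamma,\ub)\le e^{-y}$. There are at most $3g-3+n$ edges. So with probability tending to $1$, all edges satisfy $b_e(h_e-1)\le2\log n$. In particular, all cylinders wider than $2\log n$ have height one. Moreover $\ub\cdot\underline h/(2n)\to1$ in probability. Hence $2n^{1/4}\alpha_e-b_e/n^{3/4}\to0$ in probability, uniformly in $e$. Also $s_v=2T_v+O(1)$ uniformly in $v$. This proves Theorem~\ref{thm:A}. Ranking a family is continuous for the supremum norm, so (2) and (3) of Theorem~\ref{thm:B} follow.

\emph{Step 4: depth.} The distance between the poles $1$ and $2$ is the sum of their depths in $D_1$ and $D_2$, plus $O_\PP(1)$. By Proposition~\ref{prop:depth}, under $\PP^*$ it is equivalent in probability to
\[
\frac{2\log L}{\sqrt3\,\pi}\sim\frac{\sqrt3}{2\pi}\log n .
\]
This distance is $\cO_1$-measurable, so (b) gives Theorem~\ref{thm:B}(4).

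\emph{Step 5: the number of cylinders.} By Lemmas~\ref{lem:var} and~\ref{lem:corechi}, under $\PP^*$,
\[
K-\kappa\bn=\sum_{\text{roots }v}\big(X_v-\chi(b_v)\big)+o_\PP(L^{2/3}).
\]
The variable $L^{-2/3}(K-\kappa\bn-X_{v_j})$ is $\cO_j$-measurable. By Proposition~\ref{prop:forest}, it converges under $\PP^*$ to $\sigma\sqrt{M^j}\,\mathcal N$, with $\mathcal N$ independent of the limit of $\Xi$. The density $\Lambda_j^t$ does not involve $\mathcal N$, so by (a) the same holds under $\PP_n$, jointly with the coordinates outside $v_j$.

For $j\ge2$, the variable $L^{-2/3}X_{v_j}$ is $\cO_1$-measurable. Under $\PP^*$ it tends to $0$ in probability when $L\to\infty$ and then $j\to\infty$. By (b), it does so under $\PP_n$. Finally $M^j\to t$ under the conditioned law, and $L^{2/3}=\sqrt{n/t}$. This proves Theorem~\ref{thm:B}(1).
\end{proof}

\section{Applications and conjectures}\label{sec:appl}

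\subsection{Random multicurves}

Fix a complete hyperbolic surface of genus $g$ with $n$ cusps. Choose an integral multicurve uniformly among those of length at most $R$, and let $R\to\infty$. Its dual graph, the weights of its components, and their shares of the total length converge in law to $(\Gamma,\underline h,\underline\alpha)$ under $\PP_n$. This is proved in~\cite{Mir,DGZZ1} for the graph and the weights, and in~\cite{AH,Liu} for the lengths. The complementary region $v$ has Euler characteristic $-s_v/2$. Theorems~\ref{thm:A} and~\ref{thm:B} therefore give the following.

\begin{Corollary}
Fix $g$ and let $n\to\infty$. A random multicurve has $\kappa n$ distinct components, up to Gaussian fluctuations of variance $\sigma^2n$. Its longest component carries a share of order $n^{-1/4}$ of the length, and has weight one with probability tending to $1$. Its largest complementary region has area of order $n^{7/8}$. The number of its non-separating components converges in law.
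\end{Corollary}

For the last statement, note that all non-separating edges belong to the core. For $g\ge1$ the limit charges $0$ and is unbounded, by Theorem~\ref{thm:A}(1). In genus one its atom at $0$ is easy to compute.

\begin{Corollary}
For $g=1$, the probability that all cylinders are separating tends to $1/8$.
\end{Corollary}

\begin{proof}
The event says that $\Gamma$ is a tree, with one vertex of genus one. Its generating function is $G_{1,0}[\mu_x]=-\frac1{24}\log(1-\Phi'(U))$, by the genus one formula of~\cite{IZ}. By~\eqref{eq:U}, this equals
\[
-\frac1{192}\log\delta+\frac1{16}\log\int_0^1\frac{\sqrt{1-as}}{2\sqrt s}\,ds .
\]
The integral has positive real part for $x\notin[x_c,\infty)$. So the second term is analytic there, and it equals a constant plus $O(|\delta|^{1/2})$ near $x_c$. Its coefficients are $O(n^{-3/2}x_c^{-n})$ by~\cite[Theorem~VI.3]{FS}. The coefficient of $x^n$ in the sum is thus equivalent to $x_c^{-n}/(192n)$. By~\cite{CMS},
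\[
\Vol\cQ_{1,n}=\frac{\pi^{2n}}3\Big(\frac{n!}{(2n-1)!!}+\frac{2n}{(2n-1)2^n}\Big),
\]
so $Z_{1,n}/n!\sim x_c^{-n}/(24n)$. The ratio tends to $1/8$.
\end{proof}

\subsection{Odd strata}

Our proofs are restricted to principal strata, because Lemma~\ref{lem:layer} is specific to simple zeros. We expect that zeros of higher order change only the constants. The formula of~\cite{DGY} is the natural starting point for the following statement, which we have not proved.

\begin{conj}
Fix $g$. Consider odd strata of genus $g$ with $n\to\infty$ poles and zeros of bounded order, in which the number of zeros of each order, divided by $n$, converges. Then the conclusion of Theorem~\ref{thm:A} holds with the same limit, after multiplying the areas and the sizes of the layers by suitable constants. The conclusion of Theorem~\ref{thm:B}(4) holds unchanged.
\end{conj}

\appendix

\section{Proof of Lemma~\ref{lem:airy}}\label{app:airy}

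Put $r=\Re(1-a)$, so that $|\Im a|\le r$, and put $\eta=\max(\sqrt r,\beta^{-1/3})$. We take $\eps_0$ small and $\beta$ large, so that $\eta\le1/4$. Move the line of integration in $\cE_j$ to $\Im t=\arctan\eta$, and let $y=\tanh(\Re t)\in(-1,1)$. On this line,
\[
\tanh t=\frac{y(1+\eta^2)+i\eta(1-y^2)}{1+y^2\eta^2},\qquad \Big|\frac{dt}{\cosh^2t}\Big|\le(1+\eta^2)\,dy .
\]
Since $\arctan\eta\ge\eta-\eta^3/3$, we get
\[
\Im(t-a\tanh t)\ge-\frac{\eta^3}3+r\eta+(1-r)\eta y^2-r(1+\eta^2)|y| .
\]
As $r\le\eta^2$, we have $r(1+\eta^2)|y|\le\frac12\eta y^2+\frac12(1+\eta^2)^2r\eta$. The right side of the previous inequality is therefore at least $-\frac13\eta^3+\frac25r\eta+\frac14\eta y^2$. For both possible values of $\eta$ this gives
\[
\beta\,\Im(t-a\tanh t)\ge\frac{\beta r^{3/2}}{15}+\frac{\beta^{2/3}y^2}{4}-\frac13 .
\]
Moreover $|\tanh t|\lesssim|y|+\eta$ and $\eta\le\beta^{-1/3}(1+|z|^{1/2})$. Since $\beta r^{3/2}\asymp|z|^{3/2}$, integrating over $y$ proves the uniform bound.

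For bounded $z$, substitute $t=\beta^{-1/3}s$. The same estimates justify dominated convergence, and
\[
\beta^{(j+1)/3}\cE_j\longrightarrow\int(-is)^j\,e^{i(s^3/3+zs)}\,ds=2\pi(-1)^j\Ai^{(j)}(z),
\]
where the integral is taken over a horizontal line in the upper half-plane. \qed

\end{document}
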